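# Tautological bundles on Nakajima quiver varieties without flatness

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Alesio compared tautological bundles on a Nakajima quiver variety with isotypical components of the Koszul complex of the moment map. He assumed that the moment map is flat and that the bundle is sufficiently twisted. For the standard stability condition we remove both assumptions. On every quiver variety, every polynomial tautological bundle has vanishing higher cohomology, and an explicit parabolic Koszul complex computes its sections. We show that the unmodified comparison is equivalent to flatness. We also prove that every Nakajima quiver scheme is reduced.

## 1. Introduction

### 1.1 Notation

We work over $\mathbb C$. Let $Q$ be a finite quiver, possibly with loops and multiple arrows. Let $C$ be its Cartan matrix and put $(\beta,\gamma)=\beta\cdot C\gamma$. Let $V,W$ be $Q_0$-graded spaces of dimensions $v,w$, and let $G=\prod_i GL(V_i)$. Put
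$$L=\bigoplus_{a:h\to i}\operatorname{Hom}(V_h,V_i)\oplus\bigoplus_i\operatorname{Hom}(W_i,V_i),\qquad M=L\oplus L^*.$$
We write $(x,I)\in L$ and $(y,J)\in L^*$. The moment map is $\mu=\sum_a[x_a,y_a]+IJ\in\mathfrak g$.

Let $K=\mathbb C[M]\otimes\Lambda^\bullet\mathfrak g^*$ be the Koszul complex of $\mu$, placed in cohomological degrees $\le0$. Its homology $H_j(K)=H^{-j}(K)$ is the representation homology $\mathrm H_j(A,v,w)$ of [DA]. The affine quiver *scheme* is $\mathfrak M^0(v,w)=\operatorname{Spec}H_0(K)^G$.

A point of $M$ is *stable* if $\operatorname{im}I$ generates $V$ under the maps $x_a,y_a$. This is stability for any parameter with all $\theta_i>0$. On the stable locus $M^s$, the group $G$ acts freely and $\mu$ is smooth [N]. Put $\mathfrak M=(\mu^{-1}(0)\cap M^s)/G$, with its projective morphism $p:\mathfrak M\to\mathfrak M^0$.

A representation $U$ of $G$ defines a tautological bundle $\mathcal U$ on $\mathfrak M$. We call $U$ *polynomial* if it is a direct sum of representations $\bigotimes_i\mathbb S_{\lambda^{(i)}}V_i$, where the $\lambda^{(i)}$ are partitions.

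### 1.2 Previous results

* D'Alesio [DA, §§4.3–4.4] assumes that $\mu$ is flat. For generic stability he proves $p_*[\mathcal O]=[\mathcal O_{\mathfrak M^0}]=[K^G]$ in equivariant K-theory. He also proves $p_*[\mathcal U]=[H^0(\mathcal U)]=[(K\otimes U)^G]$ once $U$ is twisted by a large, unspecified power of the stability character.
* Zhou [Z], also for flat $\mu$, proves that $\mathfrak M^0$ is reduced and that $K^G\simeq\Gamma(\mathfrak M,\mathcal O)$. He records reducedness in general as unknown. Known non-flat cases include the unframed Jordan quiver [GG], unframed Dynkin quivers [BG], and the vectors $m\delta$ for extended Dynkin quivers [CY].
* The quantization theorem of Teleman [T] and Halpern-Leistner [HL] gives $(K\otimes U)^G\simeq R\Gamma(\mathfrak M,\mathcal U)$ under a weight inequality. This covers large twists, and it covers polynomial $U$ when $\mu$ is flat. I do not count these consequences as new. When $\mu$ is not flat, the inequality already fails for $U=\mathbb C$ (Theorem C).
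* Nef line bundles on $\mathfrak M$ have no higher cohomology, by Grauert–Riemenschneider vanishing. In higher rank there is Haiman's theorem for $\operatorname{Hilb}^n\mathbb C^2$ [H]. There are also vanishing theorems for irreducible homogeneous bundles of dominant weight on cotangent bundles of type A partial flag varieties [Kat, Cot].

### 1.3 New results

Put $\nu(v)=w-Cv$, and assume $\mathfrak M\ne\emptyset$. Start from $v^0=v$. As long as $\nu(v^{k-1})$ has a negative entry, choose one, say at the vertex $i_k$, and put
$$n_k=-\nu(v^{k-1})_{i_k},\qquad v^k=v^{k-1}-n_ke_{i_k}.$$
By Lemma 2.1, this stops at a dimension vector $v^+=v^l$ with $\nu(v^+)\ge0$.

Fix a graded flag $0=N^0\subset\dots\subset N^l\subset V$ with $\dim V/N^k=v^k$. Let $P_k\subset G$ be the stabilizer of $N^1,\dots,N^k$, and put
$$M_k=\{(x,I,y,J):\ JN^k=0,\ \ x_aN^j+y_aN^j\subset N^{j-1}\text{ for all }a\text{ and }1\le j\le k\},$$
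$$\mathfrak q_k=\{\xi\in\mathfrak g:\ \xi N^j\subset N^{j-1}\text{ for }1\le j\le k\}.$$
Then $\mu(M_k)\subset\mathfrak q_k$. Let $K_k=\mathbb C[M_k]\otimes\Lambda^\bullet\mathfrak q_k^*$ be the corresponding Koszul complex, so that $K_0=K$.

Let $T$ be the torus of [DA], which acts on $W$ and rescales the arrows. Let $\hbar$ be the $T$-weight of the entries of $\mu$.

**Theorem A.** *Let $Q,v,w$ be arbitrary with $\mathfrak M\neq\emptyset$, and let $U$ be any polynomial representation of $G$.*

1. *$H^q(\mathfrak M,\mathcal U)=0$ for all $q>0$.*
2. *The rational group cohomology $R\Gamma(P_l,K_l\otimes U)$ is concentrated in degree $0$. There it is isomorphic to $H^0(\mathfrak M,\mathcal U)$ as a $T$-equivariant $\mathbb C[\mathfrak M^0]$-module.*
3. *Let $\mathfrak n$ be the nilradical of a Borel subalgebra of $\mathfrak p_l$. Then*
$$\operatorname{ch}_TH^0(\mathfrak M,\mathcal U)=\oint\operatorname{ch}U\cdot\frac{\prod_{r\in\mathfrak n^*}(1-r)\prod_{r\in\mathfrak q_l^*}(1-\hbar r)}{\prod_{s\in M_l^*}(1-s)}.$$
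*The products run over weights, the denominators are expanded in powers of $s$, and $\oint$ is the constant term for a maximal torus of $P_l$.*

For $l=0$, part 3 is D'Alesio's integral formula. Transposing all maps gives the same theorem for stability $\theta<0$ and duals of polynomial representations.

For example, take one vertex, no arrows, and $v=w=2$. Then $\mathfrak M$ is a point, but the graded Euler characteristic of $K^G$ is $1+3t^2+\cdots$. Here $N^1=V$, $M_1=\operatorname{Hom}(W,V)$ and $\mathfrak q_1=0$. For $U=\mathbb S_\lambda V$, Theorem A gives the correct answer $\mathbb S_\lambda W$.

**Theorem B.** *For all $Q,v,w$, including $w=0$, the scheme $\mathfrak M^0(v,w)$ is reduced. More generally, every quiver scheme $\mu^{-1}(\zeta)/\!\!/_\theta G$, with $\zeta$ central and $\theta$ arbitrary, is reduced and normal.*

The last theorem shows that replacing $K$ by another complex in Theorem A is necessary. Put
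$$\eta_v(\beta)=\beta\cdot\nu(v)+(\beta,\beta)=\beta\cdot w-(\beta,v-\beta).$$

**Theorem C.** *The following are equivalent.*

1. *$\mu$ is flat.*
2. *$\eta_v(\beta)>0$ for all $0\le\beta\le v$ with $\beta\ne0$.*
3. *Restriction $(K\otimes U)^G\to R\Gamma(\mathfrak M,\mathcal U)$ is a quasi-isomorphism for every polynomial $U$.*
4. *$H_1(K)^G=0$.*
5. *The graded Euler characteristic of $K^G$ equals the Hilbert series of $\mathfrak M^0$.*

To my knowledge, Theorems A and B for general non-flat moment maps are new, as are the implications (4)⇒(1) and (5)⇒(1). Theorem A concerns the two standard chambers, and I make no claim about the others.

The flags used here come from Lusztig's quiver flag varieties [L] and Nakajima's Hecke correspondences [N]. The idea of viewing Hecke kernels as associated graded objects of Hodge modules appears in [CDK].

## 2. Preliminaries

### 2.1 Dimension vectors

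If $\nu(v)_i<0$, then $i$ carries no loop. At a loop-free vertex $i$, collect the incoming and outgoing maps, with suitable signs, as
$$V_i\xrightarrow{\,g\,}\widetilde V_i\xrightarrow{\,f\,}V_i,\qquad \mu_i=fg,\qquad\dim\widetilde V_i=2v_i+\nu(v)_i.\tag{2.1}$$
At a stable point, $f$ is surjective.

**Lemma 2.1.** *Every $v^k$ is nonnegative and $\mathfrak M(v^k,w)\neq\emptyset$. In particular, the procedure of §1.3 terminates. Moreover $\nu(v^k)_{i_k}=n_k$.*

*Proof.* It suffices to treat one step. Let $n=-\nu(v)_i>0$, and take a stable point with $\mu=0$. Then $g$ maps $V_i$ into $\ker f$, which has dimension $v_i-n$. Hence $\dim\ker g\ge n$. Dividing by an $n$-dimensional subspace of $\ker g$ gives a stable point of dimension $v-ne_i$ with $\mu=0$. The last assertion follows from $C_{ii}=2$. ∎

**Lemma 2.2.** *Suppose that $\nu=\nu(v)\ge0$ and that each connected component of $\operatorname{supp}v$ contains a vertex with $w_i>0$. Then $\eta_v(\beta)>0$ for all $0\le\beta\le v$ with $\beta\neq0$.*

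*Proof.* We use a computation of Kac [Kac]. Put $t_i=\beta_i/v_i\in[0,1]$ for $i\in\operatorname{supp}v$. Since $C$ is symmetric,
$$(\beta,v-\beta)=\sum_it_i(1-t_i)v_i(Cv)_i+\tfrac12\sum_{i\ne h}C_{ih}v_iv_h(t_i-t_h)^2.$$
Substituting $Cv=w-\nu$ gives
$$\eta_v(\beta)=\sum_it_i^2v_iw_i+\sum_it_i(1-t_i)v_i\nu_i-\tfrac12\sum_{i\neq h}C_{ih}v_iv_h(t_i-t_h)^2 .$$
Every term contributes nonnegatively. If all of them vanish, then $t$ is constant on each component and zero at framed vertices, so $\beta=0$. ∎

The support hypothesis holds whenever a stable point exists. So Lemma 2.2 applies to $v^+$.

### 2.2 A weight lemma

For a representation $R$ of $\mathbb G_m$, write $R=R^{<0}\oplus R^0\oplus R^{>0}$. Let $\ell(R)$ be minus the sum of its negative weights. Then $\Lambda^\bullet R^*$ has weights $\le\ell(R)$. All restrictions of complexes are derived. We use two standard facts.

**(F1)** Let $S$ be a smooth closed subvariety of a smooth variety, with normal bundle $\mathcal N$ of rank $c$. The local cohomology along $S$ of a perfect complex $\mathcal E$ has an exhaustive increasing filtration with graded pieces
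$$\mathcal E|_S\otimes\det\mathcal N\otimes\operatorname{Sym}^j\mathcal N[-c],\qquad j\ge0.$$

**(F2)** Let $Y$ be the attracting set of a fixed component $Z$ in a smooth $\mathbb G_m$-variety. If an equivariant perfect complex $\mathcal F$ on $Y$ has weights $\le m$ on $Z$, then $R\Gamma(Y,\mathcal F)$ has weights $\le m$. To see this, filter by powers of the ideal of $Z$, which has negative weights. This filtration is finite in each weight.

The next lemma is Teleman's argument [T]. We include the proof because our groups need not be reductive. We write $R\Gamma(O/H,-)$ for cohomology on the quotient stack.

**Lemma 2.3.** *Let a connected linear algebraic group $H$ act linearly on $R$. Let $\lambda:\mathbb G_m\to H$ be a cocharacter, and let $H^{\ge0}$ be the connected subgroup with Lie algebra $\mathfrak h^{\ge0}$. Let $O\subset R$ be open and $H$-stable. Let $S\subset O$ be a closed subvariety of the form*
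$$S=H\times^{H^{\ge0}}Y,\qquad Y=Z\times R^{>0},\qquad Z\subset R^0\text{ open}.$$
*Let $\mathcal E$ be an equivariant perfect complex on $O$ whose $\lambda$-weights on $Z$ are less than $\ell(R)-\ell(\mathfrak h)$. Then*
$$R\Gamma(O/H,\mathcal E)\xrightarrow{\ \sim\ }R\Gamma((O\setminus S)/H,\mathcal E).$$

*Proof.* Along $Z$, the normal bundle $\mathcal N$ of $S$ has fibres $R^{<0}/\mathfrak h^{<0}$. Its weights are negative and sum to $\ell(\mathfrak h)-\ell(R)$. So each piece $\mathcal F$ in (F1) has negative weights on $Z$. By (F2), so does $R\Gamma(Y,\mathcal F)$.

Write $H^{\ge0}=H^0\ltimes H^{>0}$, where $H^0$ is the centralizer of $\lambda$. Cohomology of the unipotent group $H^{>0}$ is computed by a complex with terms $\Lambda^\bullet(\mathfrak h^{>0})^*\otimes(-)$. It therefore preserves negativity of weights. Since $\lambda$ is central in $H^0$, an $H^0$-module with negative weights has no cohomology. Thus $R\Gamma(S/H,\mathcal F)=R\Gamma(Y/H^{\ge0},\mathcal F)=0$. ∎

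### 2.3 Generation strata

We apply Lemma 2.3 three times, always in the following way. The group $H$ acts on a graded space $\bar V$. A point of $R$ determines arrows on $\bar V$ and some framing maps into $\bar V$. Stratify $O$ by the codimension $\beta\in\mathbb N^{Q_0}$ of the subspace that the framing maps generate. If the strata $S_\beta$ are removed in order of decreasing $|\beta|$, then each is closed when it is removed.

In each application, the generated subspaces of codimension $\beta$ form one $H$-orbit. Fix one of them, $\bar V'$, and a graded complement $F$. Let $\lambda(t)$ act by $t^{-1}$ on $F$ and trivially on all other summands. Then $H^{\ge0}$ is the stabilizer of $\bar V'$.

On $S_\beta$ the generated subspace has constant rank, so it defines an equivariant morphism $S_\beta\to H/H^{\ge0}$. A point lies in $R^{\ge0}$ exactly when $\bar V'$ is invariant and contains the images of the framing maps. For such a point, generating all of $\bar V'$ is an open condition on its $R^0$-component. Hence the fibre over $\bar V'$ is $Z\times R^{>0}$ with $Z\subset R^0$ open. So $S_\beta$ has the form required in Lemma 2.3.

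A polynomial representation has weights $\le0$ for every such $\lambda$.

## 3. Comparison with the parabolic Koszul complex

Throughout this section $U$ is polynomial. Let $M_k^s\subset M_k$ be the locus where the induced point on $V/N^k$ is stable. We regard $K_k$ as a complex of sheaves on $M_k$.

**Proposition 3.1.** *Suppose $\eta_{v^k}(\beta)>0$ for all $0\le\beta\le v^k$ with $\beta\neq0$. Then*
$$R\Gamma(P_k,K_k\otimes U)\xrightarrow{\ \sim\ }R\Gamma(M_k^s/P_k,K_k\otimes U).$$
*For $k=0$ this does not require $\mathfrak M\neq\emptyset$.*

*Proof.* Apply §2.3 with $H=P_k$, $O=R=M_k$ and $\bar V=V/N^k$. The group $P_k$ surjects onto the gauge group of $\bar V$, so the orbit condition holds. Put $u=v^k-\beta$. The negative weight spaces consist of maps from $\bar V'\oplus W$ to $F$. Therefore
$$\ell(M_k)=\beta\cdot w+\beta\cdot(2-C)u,\qquad\ell(\mathfrak p_k)=\ell(\mathfrak q_k)=\beta\cdot u .$$
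The weights of $K_k\otimes U$ are at most $\ell(\mathfrak q_k)$, and
$$\ell(M_k)-\ell(\mathfrak p_k)-\ell(\mathfrak q_k)=\eta_{v^k}(\beta)>0.$$
So Lemma 2.3 removes every stratum with $\beta\ne0$. ∎

**Proposition 3.2.** *For $1\le k\le l$, both pullback maps*
$$R\Gamma(M^s_{k-1}/P_{k-1},K_{k-1}\otimes U)\to R\Gamma\big((M_k\cap M_{k-1}^s)/P_k,K_k\otimes U\big)\leftarrow R\Gamma(M_k^s/P_k,K_k\otimes U)$$
*are isomorphisms.*

*Proof.* Put $i=i_k$, $n=n_k$, $m=v_i^k$ and $\bar V=V/N^{k-1}$. Use the maps $f,g$ of (2.1) for $\bar V$. Then $\dim\bar V_i=m+n$ and $\dim\widetilde V_i=2m+n$.

*The left map.* Consider the projective morphism $\pi:P_{k-1}\times^{P_k}M_k\to M_{k-1}$. Its source parametrizes points of $M_{k-1}$ together with an $n$-dimensional subspace $N\subset\bar V_i$ killed by $g$. Let $\widetilde K_k$ be the complex induced by $K_k$ on the source. It suffices to show that the natural map $K_{k-1}\to R\pi_*\widetilde K_k$ is a quasi-isomorphism where $f$ is surjective. For this we may forget the group action.

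Choose a linear splitting $\mathfrak q_{k-1}=\operatorname{End}(\bar V_i)\oplus\mathfrak q'$, where $\mathfrak q'$ is the kernel of the natural projection. Write $\mu=(fg,\mu')$. Then
$$K_{k-1}=\operatorname{Kos}\big(fg\in\operatorname{End}\bar V_i\big)\otimes\operatorname{Kos}(\mu'),$$
$$\widetilde K_k=\operatorname{Kos}\big(fg\in\operatorname{Hom}(\bar V_i/N,\bar V_i)\big)\otimes\pi^*\operatorname{Kos}(\mu').$$
The entries of $f$ and $g$ are independent coordinates on $M_{k-1}$. So, where $f$ is surjective, the first factors resolve the structure sheaves of two smooth irreducible varieties. These are defined by
$$g\in\operatorname{Hom}(\bar V_i,\ker f)\qquad\text{and}\qquad g\in\operatorname{Hom}(\bar V_i/N,\ker f).$$
Since $\dim\ker f=m$, a general $g$ has kernel of dimension exactly $n$. Hence $\pi$ restricts to a proper birational morphism between these smooth varieties, and $R\pi_*\mathcal O=\mathcal O$ for this morphism. The projection formula proves the claim.

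*The right map.* Apply §2.3 to $\bar V$, with $H=P_k$, $R=M_k$ and $O=M_k^s$. On $O$, the generated subspace $\bar V'$ surjects onto $V/N^k$. Thus $\beta=re_i$, and we can choose $F\subset N^k/N^{k-1}$. The subspaces of this codimension that surject onto $V/N^k$ form one $P_k$-orbit. The stratum $r=0$ is $M_k\cap M^s_{k-1}$.

The negative weight spaces of $M_k$, $\mathfrak p_k$ and $\mathfrak q_k$ are, respectively,
$$\operatorname{Hom}(\widetilde V_i,F),\qquad\operatorname{Hom}(\bar V_i',F),\qquad\operatorname{Hom}((V/N^k)_i,F).$$
Hence
$$\ell(M_k)-\ell(\mathfrak p_k)-\ell(\mathfrak q_k)=r(2m+n)-r(m+n-r)-rm=r^2 .$$
So Lemma 2.3 removes every stratum with $r>0$. ∎

On $M^s$, the complex $K$ resolves $\mathcal O_{\mu^{-1}(0)}$. Apply Proposition 3.2 for $k=1,\dots,l$. Then apply Proposition 3.1 for $k=l$, using Lemma 2.2. We obtain
$$R\Gamma(\mathfrak M,\mathcal U)\cong R\Gamma(P_l,K_l\otimes U).\tag{3.1}$$
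All the maps used are $T$-equivariant and $\mathbb C[M]^G$-linear.

The group $P_l$ need not be reductive, so the right side of (3.1) could a priori have cohomology in positive degrees. The next section rules this out.

## 4. Vanishing

### 4.1 Input from Hodge theory

Let a connected reductive group $H$ act linearly on $R$. Let $\rho:X\to R$ be an equivariant projective morphism, with $X$ smooth of dimension $m$. On $X\times R^*$ consider the section $\alpha(z,\xi)=\xi\circ d\rho_z$ of the pullback of $\Omega^1_X$. Put
$$E=R(\rho\times1)_*\big[\mathcal O\xrightarrow{\alpha\wedge}\Omega_X^1\xrightarrow{\alpha\wedge}\cdots\xrightarrow{\alpha\wedge}\Omega_X^m\big],$$
with the terms in degrees $-m,\dots,0$. This is an equivariant perfect complex on $R\times R^*$.

**Lemma 4.1.**

1. *There are equivariant coherent sheaves $E^j\cong E^{-j}$ such that $E\cong\bigoplus_jE^j[-j]$ in the equivariant derived category.*
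2. *For every cocharacter of $H$ and every $b$, the complex $(R\rho_*\Omega_X^b)|_{R^0}$ has weights $\le\ell(R)$.*

*Proof.* (1) The complex $E$ is the associated graded of the filtered $\mathcal D$-module direct image
$$\rho_+\omega_X=R\rho_*(\Omega_X^{\bullet+m}\otimes\rho^*\mathcal D_R).$$
This is Laumon's formula; see [PS]. Saito's theorem [S, Théorème 5.3.1] says that this filtered complex is strict. It also says that the $j$-th power of a relatively ample class induces an isomorphism $\mathcal H^{-j}\to\mathcal H^j$ of filtered modules, up to Tate twist.

Put $E^j=\mathcal H^j(E)$. By strictness, this is the associated graded of $\mathcal H^j(\rho_+\omega_X)$. So the class $c\in H^1(X,\Omega^1_X)$ of a relatively ample line bundle induces isomorphisms $c^j:E^{-j}\to E^j$.

Choose the line bundle to be $H$-linearized, so that $c$ is invariant. Since $H$ is reductive, $c$ defines an equivariant morphism $\mathcal O_X\to\Omega_X^1[1]$. Wedge product then gives an equivariant morphism $E\to E[2]$. Deligne's criterion [De, Théorème 1.5] says that a bounded complex with such a Lefschetz operator is the sum of its shifted cohomology objects. We apply it in the equivariant derived category.

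(2) By properness, $\rho^{-1}(R^{\ge0})$ is the set of points of $X$ that have a limit as $t\to0$. By the Białynicki-Birula decomposition, it has a finite filtration by closed subsets whose differences are the attracting sets $Y$ of the fixed components $Z$.

Along $Z$, the normal bundle $\mathcal N$ of $Y$ is the negative part of $TX$. So $\Omega^b_X\otimes\det\mathcal N\otimes\operatorname{Sym}^j\mathcal N$ has weights $\le0$ on $Z$. By (F1) and (F2), the complex
$$\mathcal G=R\Gamma_{R^{\ge0}}(R,R\rho_*\Omega^b_X)$$
has weights $\le0$. Since $R^0\subset R^{\ge0}$, we have
$$(R\rho_*\Omega_X^b)|_{R^0}=\mathcal G\otimes^{\mathbf L}_{\mathbb C[R]}\mathbb C[R^0].$$
The Koszul resolution of $\mathbb C[R^0]$ raises weights by at most $\ell(R)$. ∎

### 4.2 The auxiliary variety

Write $P=P_l$ and $L_l=L\cap M_l$. Let $V^+$ be a graded space of dimension $v^+$, and define $G^+,L^+,M^+$ for $(V^+,W)$ as in §1.1. Put
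$$H=G\times G^+,\qquad\Phi=\bigoplus_i\operatorname{Hom}(V_i,V_i^+),\qquad R=\Phi\oplus L\oplus L^+ .$$
Let $R^\circ\subset R$ be the open set where $\phi\in\Phi$ is surjective.

Define a closed subvariety $X_0\subset G/P\times R^\circ$ by the following conditions on a variable flag $N^\bullet\in G/P$ and a point $(\phi,x,I,x^+,I^+)$:
$$\phi N^l=0,\qquad x_aN^j\subset N^{j-1},\qquad x_a^+\phi=\phi x_a,\qquad I^+=\phi I .$$
The group $H$ acts transitively on the pairs $(N^\bullet,\phi)$ that occur, with stabilizer isomorphic to $P$. The pair $(x^+,I^+)$ is determined by the other data. Hence $X_0=H\times^PL_l$, which is smooth.

The vector group $\mathsf T=\bigoplus_{a:h\to i}\operatorname{Hom}(V_h^+,V_i)$ acts on $G/P\times R$ by
$$x_a\mapsto x_a+\tau_a\phi,\qquad x_a^+\mapsto x_a^++\phi\tau_a .$$
This action preserves $X_0$.

Let $X$ be a functorial resolution of singularities of the closure of $X_0$ in $G/P\times R$ [Ko, Chapter 3]. The group $H\ltimes\mathsf T$ acts on $X$. The map $\rho:X\to R$ is projective and equivariant, and $\rho^{-1}(R^\circ)=X_0$.

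Let $E$ be the complex of §4.1. Let $E'$ be its restriction to the subspace of $R\times R^*$ on which the $\Phi^*$-coordinate vanishes. After changing the sign of the $L^{+*}$-coordinate, we identify this subspace with
$$\mathbb A=\Phi\oplus M\oplus M^+ .$$
Thus $E'$ is the direct image from $X\times L^*\times L^{+*}$ of $(\Omega_X^{\bullet+m},\alpha\wedge)$, where
$$\alpha=\operatorname{tr}\Big(\sum_ay_a\,dx_a+J\,dI\Big)-\operatorname{tr}\Big(\sum_ay_a^+dx^+_a+J^+dI^+\Big).$$
Let $\mathbb A^\circ\subset\mathbb A$ be the locus where $\phi$ is surjective. Finally, define a character $\kappa$ of $H$ by
$$\kappa=\prod_i(\det V_i)^{o_i-v_i}(\det V_i^+)^{c_i},\qquad o_i=\sum_{a:i\to h}v_h,\qquad c_i=v_i^+-w_i-\sum_{a:h\to i}v_h^+ .$$

**Lemma 4.2.** *$R\Gamma(\mathbb A^\circ/H,E'\otimes\kappa^{-1}\otimes U)\cong R\Gamma(P,K_l\otimes U)$.*

*Proof.* The complex $(\Omega_X^{\bullet+m},\alpha\wedge)$ is $\omega_X\otimes\operatorname{Kos}(\alpha)$. So the left side is the cohomology of $\omega_{X_0}\otimes\kappa^{-1}\otimes\operatorname{Kos}(\alpha)\otimes U$ on the stack
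$$(X_0\times L^*\times L^{+*})/H=(L_l\times L^*\times L^{+*})/P .$$

*The Koszul complex.* We have $\mathfrak h/\mathfrak p=\mathfrak g/\mathfrak p'$, where $\mathfrak p'=\{\xi\in\mathfrak p:\xi V\subset N^l\}$. The annihilator of $\mathfrak p'$ under the trace form is $\mathfrak q_l$. Along $L_l$ we therefore have an exact sequence
$$0\to\mathfrak q_l\otimes\mathcal O\to\Omega^1_{X_0}\to L_l^*\otimes\mathcal O\to0 .$$
The image of $\alpha$ in $L_l^*$ is a surjective linear function on $L^*\times L^{+*}$. It vanishes exactly when $(y,J)$ annihilates $\ker(L_l\to L^+)$ and $(y^+,J^+)$ is the induced functional on $L^+$.

Annihilating this kernel means $JN^l=0$ and $y_aN^j\subset N^j$ for all $a,j$. Since $i_j$ has no loop, the last condition is equivalent to $y_aN^j\subset N^{j-1}$. So these independent linear equations cut out a copy of $M_l$.

On $M_l$, the form $\alpha$ takes values in $\mathfrak q_l$. Its value on $\xi\in\mathfrak g$ is
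$$\operatorname{tr}\Big(\sum_ay_a[\xi,x_a]+J\xi I\Big)=\operatorname{tr}(\xi\mu).$$
Hence restriction gives a $P$-equivariant quasi-isomorphism $\operatorname{Kos}(\alpha)\to K_l$.

*The twist.* The line bundle $\omega_{X_0}$ corresponds to the character $\det\mathfrak q_l\otimes(\det L_l)^{-1}$ of $P$. Split the flag into blocks. In the determinant of a space of block matrices, the exponent of a block's determinant is the total dimension mapping into that block minus the total dimension to which it maps. Using (2.1) and $\nu(v^j)_{i_j}=n_j$, we obtain these exponents:

| block | in $\det\mathfrak q_l$ | in $\det L_l$ |
|---|---|---|
| $N^j/N^{j-1}$, with $i=i_j$ | $2v_i^j+n_j-v_i$ | $2v_i^j+n_j-o_i$ |
| $V_i^+$ | $v_i^+-v_i$ | $w_i+\sum_{a:h\to i}v_h^+-o_i$ |

The differences are $o_i-v_i$ in the first row and $o_i-v_i+c_i$ in the second. So the character is $\kappa|_P$, and the twist cancels. ∎

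**Lemma 4.3.** *Restriction gives an isomorphism*
$$R\Gamma(\mathbb A/H,E'\otimes\kappa^{-1}\otimes U)\xrightarrow{\ \sim\ }R\Gamma(\mathbb A^\circ/H,E'\otimes\kappa^{-1}\otimes U).$$

*Proof.* Apply §2.3 to the $H$-module $\mathbb A$, with $\bar V=V^+$, arrows $x^+,y^+$, and framing maps $\phi,I^+$. Let $\mathbb A^{\rm gen}\supset\mathbb A^\circ$ be the open stratum $\beta=0$.

Take $\beta\neq0$ and put $u=v^+-\beta$. The cocharacter $\lambda$ lies in $G^+$. It acts trivially on $U$, and with weight $c\cdot\beta=\sum_i c_i\beta_i$ on $\kappa^{-1}$.

The complex $E'$ is an iterated extension of shifts of the pullbacks of the $R\rho_*\Omega_X^b$ along $\mathbb A\to R$. By Lemma 4.1(2), the weights of $E'\otimes\kappa^{-1}\otimes U$ on the fixed locus are at most $\ell(R)+c\cdot\beta$. Also
$$\ell(\mathbb A)-\ell(R)=\ell(L^{+*})=\sum_{a:h\to i}u_i\beta_h,\qquad\ell(\mathfrak h)=u\cdot\beta.$$
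Therefore
$$\begin{aligned}\ell(\mathbb A)-\ell(\mathfrak h)-\ell(R)-c\cdot\beta&=w\cdot\beta-2v^+\!\cdot\beta+\beta\cdot\beta+\sum_{a:h\to i}\big(v_i^+\beta_h+v_h^+\beta_i-\beta_i\beta_h\big)\\&=\beta\cdot\nu(v^+)+\tfrac12(\beta,\beta)\\&=\tfrac12\big(\beta\cdot\nu(v^+)+\eta_{v^+}(\beta)\big).\end{aligned}$$
This is positive, because $\nu(v^+)\ge0$ and by Lemma 2.2. So Lemma 2.3 lets us restrict to $\mathbb A^{\rm gen}$.

It remains to show that $\operatorname{supp}E'\cap\mathbb A^{\rm gen}\subset\mathbb A^\circ$. The support of $E'$ lies in the image of the zero locus of $\alpha$. The identities $x_a^+\phi=\phi x_a$ and $I^+=\phi I$ hold on all of $X$ by continuity. At a zero of $\alpha$, contraction with the vector field of $\tau\in\mathsf T$ gives
$$\sum_a\operatorname{tr}\big((\phi y_a-y_a^+\phi)\tau_a\big)=0.$$
Since $\tau$ is arbitrary, $y_a^+\phi=\phi y_a$. So on the support, $\operatorname{im}\phi$ is invariant under $x^+,y^+$ and contains $\operatorname{im}I^+$. On $\mathbb A^{\rm gen}$ this forces $\operatorname{im}\phi=V^+$. ∎

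### 4.3 Proof of Theorem A

Combining (3.1) with Lemmas 4.2, 4.3 and 4.1(1) gives
$$R\Gamma(\mathfrak M,\mathcal U)\cong\bigoplus_jD_j[-j],\qquad D_j=R\Gamma\big(\mathbb A/H,\ E^j|_{\mathbb A}\otimes\kappa^{-1}\otimes U\big),\qquad D_j\cong D_{-j}.$$
The derived restriction $E^j|_{\mathbb A}$ lies in degrees $\le0$. Since $\mathbb A$ is affine and $H$ is reductive, each $D_j$ also lies in degrees $\le0$.

For $j>0$, the summand $D_{-j}[j]$ lies in negative degrees. But $R\Gamma(\mathfrak M,\mathcal U)$ lies in degrees $\ge0$. Hence $D_{-j}=0$, and so $D_j=0$ as well. Thus $R\Gamma(\mathfrak M,\mathcal U)\cong D_0$ is concentrated in degree $0$. This proves part 1, and part 2 follows from (3.1).

For part 3, let $B\subset P$ be a Borel subgroup with maximal torus $\mathbb T$ and nilradical $\mathfrak n$. For rational $P$-modules,
$$H^*(P,-)=H^*(B,-)=H^*(\mathfrak n,-)^{\mathbb T}.$$
Give linear functions on $M_l$ degree $1$ and $\mathfrak q_l^*$ degree $2$. This grading comes from a one-parameter subgroup of $T$, and each graded piece of $K_l$ is finite-dimensional. The $T$-equivariant Euler characteristic of $(\Lambda^\bullet\mathfrak n^*\otimes K_l\otimes U)^{\mathbb T}$ is the stated constant term. ∎

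## 5. Proof of Theorem C

We may assume $v\ne0$. Add to $Q$ a vertex $\infty$ with $w_i$ arrows to each vertex $i$. Put $\gamma=(1,v)$, and write $\mathsf p(\cdot)=1-\frac12(\cdot,\cdot)$ for the enlarged quiver. Then $2\mathsf p(\gamma)=d$, where $d=\dim M-2\dim G$. We use two theorems of Crawley-Boevey.

* [CB1, Theorem 1.1]: $\mu$ is flat if and only if $\mathsf p(\gamma)\ge\sum_t\mathsf p(\gamma_t)$ for every decomposition $\gamma=\sum_t\gamma_t$ into positive roots. Equivalently, this holds for every decomposition into nonzero dimension vectors.
* [CB2, Corollary 1.4]: $\mathfrak M^0$ is irreducible of dimension $2\max\sum_t\mathsf p(\gamma_t)$, where the maximum is over decompositions into positive roots.

The implication (1)⇒(2) follows from the identity
$$\mathsf p(\gamma)-\mathsf p(\gamma-\beta)-\mathsf p(\beta)=\eta_v(\beta)-1.$$
The implication (2)⇒(3) is Proposition 3.1 with $k=0$.

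Assume (3). The complex $K^G$ lies in degrees $\le0$, and $R\Gamma(\mathfrak M,\mathcal O)$ lies in degrees $\ge0$. So $H_j(K)^G=0$ for $j>0$, which gives (4) and (5).

Now assume that $\mu$ is not flat. We show that (4) and (5) both fail. The two quoted theorems give $\dim\mathfrak M^0\ge d+2$.

Let $K'$ be the Koszul complex of the composite $M\to\mathfrak g\to\mathfrak g/\mathbb C\,\mathrm{id}_V$, and put $z=\operatorname{tr}\mu$. Then $K$ is the cone of multiplication by $z$ on $K'$. Put $\mathcal R=H_0(K')^G$, so that $\mathcal R/(z)=\mathbb C[\mathfrak M^0]$.

A point where $\mu$ is a nonzero scalar is stable. Indeed, on the quotient of $V$ by the generated subspace, $\mu$ is a sum of commutators and so has trace zero. Since $G$ acts freely and $\mu$ is smooth on the stable locus, $\operatorname{Spec}\mathcal R[z^{-1}]$ is empty or has dimension $d+1$. Consequently
$$\dim\mathcal R=\dim\mathcal R/(z).$$
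So $z$ is a zero divisor on $\mathcal R$. The long exact sequence of the cone shows that $H_1(K)^G$ surjects onto $\ker(z:\mathcal R\to\mathcal R)$. Hence (4) fails.

The graded Euler characteristic of $K^G$ is
$$(1-t^2)\sum_j(-1)^j\operatorname{Hilb}\big(H_j(K')^G;t\big).$$
Each $H_j(K')^G$ is a finitely generated $\mathcal R$-module. So the pole order of this expression at $t=1$ is less than $\dim\mathcal R=\dim\mathfrak M^0$. The Hilbert series of $\mathfrak M^0$ has pole order exactly $\dim\mathfrak M^0$. Hence (5) fails. ∎

## 6. Proof of Theorem B

The next lemma is proved in [CB2, §2] for the underlying reduced varieties. We prove it for schemes and then follow the case division used there.

**Lemma 6.1.** *If $\nu(v)_i<0$, then $\mathfrak M^0(v,w)\cong\mathfrak M^0(v-e_i,w)$ as schemes.*

*Proof.* Use (2.1), with $m=v_i$ and $n=\dim\widetilde V_i<2m$. Put
$$\mathcal B_m=\mathbb C[f,g]/(fg),\qquad A=gf\in\operatorname{End}(\mathbb C^n).$$
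By the fundamental theorems of invariant theory, $\mathbb C[f,g]^{GL_m}$ is $\mathbb C[A]$ modulo the minors of size $m+1$.

By the Reynolds operator, the invariants in the ideal $(fg)$ are the functions $\operatorname{tr}(fg\psi)$, where $\psi$ is an equivariant polynomial map to $\operatorname{End}(\mathbb C^m)$. By the first fundamental theorem, such maps are generated over the invariants by the identity and by the maps $fDg$, with $D$ a constant matrix. Therefore
$$\mathcal B_m^{GL_m}=\mathbb C[A]/(\operatorname{tr}A,\ A^2,\ \text{minors of size }m+1).\tag{6.1}$$

We claim that the minors of size $m$ also vanish in this ring. On $\Lambda^\bullet(\mathcal B_m^{\,n})$, let $\varepsilon$ be the product of the exterior multiplications by the $m$ columns of $g$. Let $\iota$ be the product of the contractions with the $m$ rows of $f$. The anticommutator of one such multiplication with one such contraction is an entry of $fg$, hence zero. Thus $\varepsilon\iota=\pm\iota\varepsilon$.

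On $\Lambda^m$, the operator $\iota\varepsilon$ factors through $\Lambda^{2m}=0$, while $\varepsilon\iota=\pm\Lambda^mA$. This proves the claim. By (6.1), $\mathcal B_m^{GL_m}$ and $\mathcal B_{m-1}^{GL_{m-1}}$ are the same quotient of $\mathbb C[A]$.

The equations $\mu_h=0$ for $h\ne i$ involve $f,g$ only through $A$. By exactness of invariants, $H_0(K)^{GL(V_i)}$ is obtained from $\mathcal B_m^{GL_m}$ by adjoining the other variables and imposing these equations. It is therefore the same ring for $v$ and for $v-e_i$. Taking invariants under the remaining factors of $G$ proves the lemma. ∎

*Proof of Theorem B.* We show that $\mathfrak M^0(v,w)$ is reduced by induction on $|v|$, for all $Q$ and $w$ at once. Delete the vertices with $v_i=0$. A product of reduced $\mathbb C$-schemes is reduced, so we may assume that $Q$ is connected. By Lemma 6.1 we may assume $\nu(v)\ge0$.

Suppose $w\ne0$. Lemma 2.2 and Proposition 3.1 give $H_0(K)^G=\Gamma(\mathfrak M,\mathcal O)$, which is reduced. This case does not use the induction.

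Suppose $w=0$. Then $Cv\le0$, so $v$ lies in the fundamental region. By [CB1, Theorem 8.1], at least one of the following three cases holds.

*(a) The preprojective algebra has a simple module of dimension $v$.* Then $\mu^{-1}(0)$ is reduced by [CB1, Theorem 1.2], and so is its quotient.

*(b) Some $v_i$ equals $1$.* The equation $\mu_i=0$ follows from the other equations by taking traces. The factor $GL(V_i)$ can be dropped because scalars act trivially. Delete $i$, and regard the edges joining it to the other vertices as framing. This identifies $\mathfrak M^0$ with the product of a framed quiver scheme with smaller $|v|$ and an affine space, which comes from the loops at $i$. The induction hypothesis applies.

*(c) $Q$ is extended Dynkin and $v=m\delta$.* We use the framing argument of [GG, CY]. Let $0$ be an extending vertex. Then $\mathfrak M^0(m\delta,0)$ is a closed subscheme of $\mathfrak M^0(m\delta,e_0)$. The latter has $\nu=e_0\ge0$, so it is reduced by the case $w\neq0$. Its moment map is flat by Lemma 2.2 and Theorem C.

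By [CB2, Corollary 1.4], the larger scheme is irreducible of dimension $2m$, and the smaller one has dimension at least $2m\,\mathsf p(\delta)=2m$. The two schemes therefore coincide. This completes the induction.

Finally, let $\zeta$ and $\theta$ be arbitrary. Every completed local ring of $\mu^{-1}(\zeta)/\!\!/_\theta G$ at a closed point is isomorphic to the completed local ring at the origin of an affine quiver scheme $\mathfrak M^0(\hat v,0)$ for another quiver. This is the slice theorem of Crawley-Boevey [CB3] and Bellamy–Schedler [BS], stated for schemes in [Z, §2]. Reducedness follows. The underlying reduced scheme of $\mathfrak M^0(\hat v,0)$ is normal by [CB3, Theorem 1.1], so normality follows as well. ∎
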